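\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{defn}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\P{\mathbb P}
\def\A{\mathbb A}
\def\O{\mathcal O}
\def\X{\mathsf X}
\def\N{\mathcal N}
\def\om{\overline{\mathcal M}}
\def\kb{\bar\kappa}
\def\pf{\noindent{\bf Proof. }}

\begin{document}

\title[Symplectic invariance of affine uniruledness]{Fractional contact orders and the symplectic invariance of affine uniruledness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

It is usually hard to decide which algebraic properties of a variety are remembered by its symplectic structure. For projective manifolds, Koll\'ar \cite{K2} and Ruan \cite{R} proved that uniruledness is such a property. For the Kodaira dimension, see the recent work \cite{W} on threefolds. A smooth affine variety $U\subset\C^N$ is also a symplectic manifold, and up to symplectomorphism it does not depend on the embedding \cite{EG}. One may therefore ask whether its symplectic structure detects covering families of rational curves with a given number of punctures, and whether it detects the log Kodaira dimension $\kb(U)$. McLean \cite{M} began the study of both questions and obtained partial answers. We settle the first one. We also settle the second one for the two extreme values of $\kb$, in every dimension.

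We begin with the definitions (details are in \S\ref{s2}). The variety $U$ is {\em $k$-uniruled} if a general point of $U$ lies in the image of a nonconstant morphism from $\P^1$ minus at most $k$ points. For $k=1$ this is $\A^1$-uniruledness. On the symplectic side, $U$ is the completion of a Liouville domain $M$. McLean calls $M$ {\em $(k,\Lambda)$-uniruled} if, for every convex almost complex structure, each point lies on a proper holomorphic curve of genus zero with at most $k$ ends and area at most $\Lambda$. He proved that the symplectic property implies the algebraic one. The main result of this paper is the converse.

\begin{theorem}\label{t1}
Let $U$ be a smooth complex affine variety and $k\ge1$. Then $U$ is $k$-uniruled if and only if its Liouville domains are $(k,\Lambda)$-uniruled for some $\Lambda$. In particular, $k$-uniruledness is a symplectic invariant of smooth affine varieties.
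\end{theorem}

The cases $k=1$ and $k=2$ give the following.

\begin{theorem}\label{t2}
Let $U$ and $V$ be smooth complex affine varieties of dimension $n$.
\begin{enumerate}
\item If $U$ and $V$ are symplectomorphic, then
$$\kb(U)=-\infty\iff\kb(V)=-\infty,\qquad \kb(U)=n\iff\kb(V)=n.$$
\item Suppose that a Liouville domain of $V$ embeds exactly in a Liouville domain of $U$. Then $\kb(V)\ge0$ implies $\kb(U)\ge0$, and $\kb(V)=n$ implies $\kb(U)=n$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{c3}
If a Liouville domain of a smooth affine variety $U$ contains an exact Lagrangian torus, then $\kb(U)\ge0$.
\end{corollary}

The difficulty in Theorem \ref{t1} is the following. Compactify $U$ to $X$ by a divisor $D$. A curve with one puncture may be highly tangent to $D$, so its homology class does not record the number of punctures. A curve in the same class, for another almost complex structure, may meet $D$ at many points and may have components inside $D$.

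We deal with this by the {\em fractional contact order}, which Chen, Li, Sun and Zhao \cite{CLSZ} use to build relative orbifold Gromov--Witten theory and its degeneration formula. The intersection number of an orbifold curve with a divisor is a sum of rational contact orders, whose fractional parts are fixed by the monodromies. We give each component of $D$ an orbifold structure of order $r$. There is then an ample orbifold line bundle $\mathcal H$ supported on $D$, and for $r$ large our curves satisfy
$$0<\deg\mathcal H<1 .$$
Instead of degenerating the target, we cut the curve along a contact hypersurface. Every outer piece has positive degree, by Stokes' theorem. A piece without an orbifold marked point would have integral degree, which is impossible. Hence $k$ orbifold marked points allow at most $k$ ends. The same count controls the compactness of the moduli space, and lets us run the argument of Koll\'ar and Ruan on the orbifold.

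Here is the plan. In \S\ref{s2} and \S\ref{s3} we recall what is needed about affine varieties and orbifold Gromov--Witten theory. The main work is in \S\ref{s4}, where we produce a nonzero invariant, and \S\ref{s5}, where we cut the curves. Theorem \ref{t2} is deduced in \S\ref{s6}. Two bend-and-break arguments are placed in the appendix.

We close with some comparisons with earlier work.
\begin{itemize}
\item McLean \cite{M} proves the ``if'' part of Theorem \ref{t1}, which we quote. He obtains the other direction under additional hypotheses on a compactification, using its ordinary Gromov--Witten invariants. He deduces that uniruledness of a compactification is a symplectic invariant, that $\kb$ is invariant for acyclic surfaces, and that certain threefolds with $\kb=2$ are not symplectomorphic to threefolds of log general type.
\item Zhou \cite{Z} and Li \cite{L} obtain $(1,\Lambda)$-uniruledness from dilations in equivariant symplectic cohomology. Our hypothesis is algebraic, and we do not construct a dilation.
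\item The use of root constructions to impose tangency is due to Cadman \cite{C}; see also \cite{ACW,TY}. We need no comparison between orbifold and relative or logarithmic invariants. The use of Stokes' theorem in \S\ref{s5} is a form of the integrated maximum principle of \cite{AS}.
\item To pass from curves to $\kb$ we need logarithmic bend-and-break, conjectured by Keel and McKernan \cite{KM}. For recent work on general pairs see \cite{CT,Xu}. We claim no priority for this algebraic step, and include proofs because the affine case is short. The statements about $\kb=n$ use one theorem of the preprint \cite{Xu}. Theorem \ref{t1}, the statements about $\kb=-\infty$ and Corollary \ref{c3} do not.
\item We do not separate the values $0,\dots,n-1$ of $\kb$ from one another. For surfaces, the only remaining question is whether $\kb=0$ and $\kb=1$ can be symplectomorphic.
\end{itemize}

\section{Review of uniruled affine varieties}\label{s2}

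\subsection{Punctured rational curves}\label{s21}
Let $U$ be a smooth connected affine variety of dimension $n\ge1$. By resolution of singularities there is a smooth projective compactification $X$ such that $D=X\setminus U=\sum_iD_i$ has simple normal crossings and supports a very ample divisor
$$H=\sum_ia_iD_i,\qquad a_i\in\Z_{>0}.$$
We embed $X\subset\P^N$ so that $H$ is the section by the hyperplane at infinity. Thus $U$ is closed in $\A^N$. By definition, $\kb(U)$ is the Iitaka dimension of $K_X+D$.

A {\em punctured curve} is a nonconstant map $f:\P^1\to X$ whose image is not contained in $D$. Its {\em punctures} are the points $x_1,\dots,x_k$ of $f^{-1}(D)$, and $k\ge1$ because $U$ is affine. Its {\em degree} is $\deg f^*H$. Its {\em contact data} $u=(u_{ji})$ are defined by $f^*D_i=\sum_ju_{ji}x_j$. Set
$$c(f)=-(K_X+D)\cdot f_*[\P^1],$$
$$N_f=\operatorname{coker}\Big(df:T_{\P^1}\big(-\textstyle\sum_jx_j\big)\to f^*T_X(-\log D)\Big).$$

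Fix $p\in U$, a class $\beta$ and contact data $u$. Let $\N_{\beta,u}(p)$ be the moduli space of tuples $(f;x_0,x_1,\dots,x_k)$ with this class and these contact data, and with $f(x_0)=p$. Its tangent and obstruction spaces are $H^0$ and $H^1$ of $N_f(-x_0)$ (cf. \cite[\S5]{KM}). By Riemann--Roch,
\begin{equation}\label{e-dim}
\chi(N_f(-x_0))=c(f)+k-2 .
\end{equation}

\begin{lemma}\label{l-free}
There is a countable union $\Xi$ of proper closed subsets of $U$ such that $H^1(N_f(-1))=0$ for every punctured curve $f$ meeting $U\setminus\Xi$. Hence for $p\notin\Xi$ the space $\N_{\beta,u}(p)$ is smooth of dimension $c(f)+k-2$.
\end{lemma}

\pf The punctured curves with $H^1(N_f(-1))\neq0$ are parametrized by countably many smooth varieties $T$, on each of which the contact data are constant. It suffices to show that the evaluation map $F:\P^1\times T\to X$ is not dominant. Suppose that it is. By generic smoothness, $dF$ is onto at some point $(t,f)$ with $f(t)\in U$.

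A tangent vector to $T$ at $f$ lifts, locally on $\P^1$, to a vector field tangent to the divisors of punctures. Since the contact orders are constant, $dF$ sends such a lift to a section of $f^*T_X(-\log D)$. Two lifts differ by a section of $T_{\P^1}(-\sum x_j)$. We therefore get global sections of $N_f$, and they generate $N_f$ at $t$. So $N_f$ modulo torsion is a sum of line bundles of nonnegative degree. Then $H^1(N_f(-1))=0$, a contradiction. q.e.d.

\medskip
We enlarge $\Xi$ so that each of the countably many families of punctured curves either sweeps out all of $U\setminus\Xi$ or misses it. Points outside $\Xi$ are called {\em very general}. Then $U$ is $k$-uniruled if and only if one, or equivalently every, very general point lies on a punctured curve with at most $k$ punctures.

\subsection{Liouville domains}\label{s22}
A {\em Liouville domain of $U$} is a Liouville domain whose completion is symplectomorphic to $U$ with the standard form of $\C^N$. We use the following model. Let $s$ be the section of $\O(H)$ defining $H$, and give $\O(H)$ the Fubini--Study metric. With $dd^c=\frac{i}{2\pi}\partial\bar\partial$, put
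$$\varphi=-\log\|s\|^2,\qquad\lambda=d^c\varphi,\qquad\omega=d\lambda .$$
For $R$ large, $(\{\varphi\le R\},\lambda)$ is a Liouville domain of $U$; see \cite{EG}, \cite[\S4b]{S} and \cite[Chapter 11]{CE}.

\begin{defn}[\cite{M}]
Let $(M,\lambda)$ be a Liouville domain with interior $M^\circ$. An almost complex structure $J$ compatible with $d\lambda$ is {\em convex} if $\lambda\circ J=d\rho$ near $\partial M$, for a function $\rho$ which has $\partial M$ as a regular level set and attains its maximum there.

The domain $M$ is {\em $(k,\Lambda)$-uniruled} if the following holds for every convex $J$ and every $p\in M^\circ$ near which $J$ is integrable. There is a proper $J$-holomorphic map $S\to M^\circ$ through $p$, of area at most $\Lambda$, where $S$ is a connected Riemann surface of genus zero with $\dim H_1(S;\Q)\le k-1$.
\end{defn}

\begin{theorem}[{McLean \cite[\S2]{M}}]\label{t-mclean}\
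\begin{enumerate}
\item If $M'\subset M$ is an exactly embedded Liouville domain of codimension zero and $M$ is $(k,\Lambda)$-uniruled, then so is $M'$.
\item Being $(k,\Lambda)$-uniruled for some $\Lambda$ depends only on the symplectomorphism type of the completion.
\item If a Liouville domain of a smooth affine variety is $(k,\Lambda)$-uniruled, then the variety is $k$-uniruled.
\end{enumerate}
\end{theorem}

\section{Review of orbifold Gromov--Witten theory}\label{s3}

\subsection{The root orbifold}\label{s31}
Let $r$ be a prime, and let $\pi:\X\to X$ be the orbifold obtained by taking an $r$-th root of each $D_i$. Suppose that the components of $D$ through a point are $\{z_1=0\},\dots,\{z_l=0\}$. Then $\X$ has a chart with coordinates $(w_1,\dots,w_l,z_{l+1},\dots,z_n)$, where $z_i=w_i^r$, and with group $\mu_r^l$. Over $U$ the map $\pi$ is an isomorphism.

There are orbifold line bundles $\mathcal L_i$ with $\mathcal L_i^r=\pi^*\O(D_i)$, and sections $\sigma_i$ given locally by $w_i$. Put
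$$\mathcal H=\bigotimes_i\mathcal L_i^{a_i},\qquad\sigma=\prod_i\sigma_i^{a_i}.$$
Then $\mathcal H^r=\pi^*\O(H)$ and $\sigma^r=s$.

\begin{lemma}\label{l-form}
Let $M\subset U$ be compact. There is a Hermitian metric on $\pi^*\O(H)$ whose curvature $\omega_\X$ is a K\"ahler form on $\X$, and for which $-\log\|s\|^2-\varphi$ is constant near $M$.
\end{lemma}

\pf Give $\mathcal L_i$ the $r$-th root of a metric on $\O(D_i)$. Choose $\delta>0$ with $\|\sigma_i\|^2>\delta$ on $M$ for all $i$. Let $\chi$ be a smooth function with $\chi(t)=t$ near $0$ and $\chi$ constant for $t\ge\delta$. Replace $\varphi$ by $\varphi+\epsilon\sum_i\chi(\|\sigma_i\|^2)$. The curvature becomes
$$\pi^*\omega+\epsilon\sum_idd^c\chi(\|\sigma_i\|^2).$$
The form $\pi^*\omega$ is semipositive. Its kernel at a point $x$ is spanned by the vectors $\partial/\partial w_i$ with $x\in D_i$. The summands with $x\in D_i$ are positive multiples of $\sqrt{-1}\,dw_i\wedge d\bar w_i$ at $x$. The other summands are locally pulled back from $X$, so they vanish on the kernel. By compactness the curvature is positive for small $\epsilon$. q.e.d.

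\subsection{The invariants}\label{s32}
Fix $\beta\in H_2(X;\Z)$ and nonzero vectors $u_1,\dots,u_k$ with entries $0\le u_{ji}<r$. Let $g_j$ be the monodromy which acts on $\mathcal L_i$ by $e^{2\pi\sqrt{-1}u_{ji}/r}$. Let $J$ be an almost complex structure compatible with $\omega_\X$, and let $p\in U$. We write $\om(J,p)$ for the space of genus zero stable orbifold $J$-holomorphic maps $f:\mathsf C\to\X$ of class $\beta$ with
\begin{itemize}
\item an ordinary marked point $x_0$ such that $f(x_0)=p$;
\item orbifold marked points $x_1,\dots,x_k$ with monodromies $g_1,\dots,g_k$.
\end{itemize}
The orbifold points of $\mathsf C$ are marked points or nodes, and the nodes are balanced. Let $ev_1:\om(J,p)\to X$ be the evaluation at $x_1$.

A map with smooth domain is {\em regular} if its linearized Cauchy--Riemann operator is onto. Here variations of the marked domain are allowed, and the constraint $f(x_0)=p$ is imposed. We use only the following standard properties of the invariants of Chen and Ruan.

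\begin{theorem}[\cite{CR1,CR2}]\label{t-gw}
The space $\om(J,p)$ is compact. For $m\ge0$ there is a Gromov--Witten invariant
$$I_m=\langle[pt],\,H^m1_{g_1},\,1_{g_2},\dots,1_{g_k}\rangle^\X_{0,\beta},$$
independent of $J$, with these properties.
\begin{enumerate}
\item If $\om(J,p)$ is empty for some $J$ and $p$, then $I_m=0$.
\item Suppose that $J$ is integrable and that every element of $\om(J,p)$ has smooth domain and is regular. Then $\om(J,p)$ is a complex orbifold, and $I_m$ is a positive multiple of $\int_{\om(J,p)}ev_1^*H^m$.
\end{enumerate}
\end{theorem}

\section{Moduli space of orbifold maps of small degree}\label{s4}

\subsection{Fractional contact order}\label{s41}
Let $f\in\om(J,p)$. Let $\Sigma\subset\mathsf C$ be a compact subsurface, possibly nodal, whose boundary consists of smooth circles that avoid the nodes and are mapped into $U$. We denote by $e(\Sigma)\in\Z$ the degree of $f^*\O(H)$ on $\Sigma$ relative to the trivialization $s$ along $\partial\Sigma$. This number is additive under cutting, and it is zero if $f(\Sigma)\subset U$.

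The next lemma is a version, for surfaces with boundary, of the formula in \cite{CLSZ} expressing an intersection number as a sum of fractional contact orders.

\begin{lemma}\label{l-frac}
If $\Sigma$ contains none of $x_1,\dots,x_k$, then $e(\Sigma)\in r\Z$.
\end{lemma}

\pf The number $e(\Sigma)/r$ is the orbifold degree of $f^*\mathcal H$ relative to $\sigma$. We compute it on the normalization of $\Sigma$. At an orbifold point of order $h$, with uniformizing coordinate $\tau$, the bundle has an equivariant local section $\tau^a$ with $0\le a<h$. Extend these sections and $\sigma|_{\partial\Sigma}$ to a smooth section with isolated zeros. An orbifold point contributes $a/h$ to the degree, and every other zero contributes an integer. All orbifold points are branches of nodes. Since the nodes are balanced, the contributions of the two branches add up to an integer. q.e.d.

\subsection{Curves of minimal type}\label{s42}
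Assume that a very general point $p_0\in U$ lies on a punctured curve. We make the following choices, in order.
\begin{enumerate}
\item $k$ is the least number of punctures of a punctured curve through $p_0$.
\item $d$ is the least degree of a punctured curve through $p_0$ with $k$ punctures.
\item $\beta$ and $u$ are the class and the contact data of one such curve of degree $d$. We put $\N=\N_{\beta,u}(p_0)$.
\item $r$ is a prime with $r>d$.
\end{enumerate}
Then $0\le u_{ji}\le d<r$, so \S\ref{s32} applies. Every $f\in\N$ is birational onto its image. Otherwise the normalization of the image would be a curve through $p_0$ with at most $k$ punctures and smaller degree. In particular the points of $\N$ have no automorphisms.

Let $J_0$ be the complex structure of $\X$. Each $f\in\N$ lifts uniquely to an element of $\om(J_0,p_0)$. Indeed, let $t$ be a coordinate at $x_j$ and put $t=\tau^r$. Then $z_i\circ f$ is $t^{u_{ji}}$ times a unit, and the lift is
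\begin{equation}\label{e-lift}
w_i=\tau^{u_{ji}}\cdot(\text{a unit in }t).
\end{equation}

\begin{prop}\label{p-all}
Every element of $\om(J_0,p_0)$ is the lift of an element of $\N$.
\end{prop}

\pf Let $f\in\om(J_0,p_0)$. Since $\mathsf C$ is connected and $\beta\ne0$, some nonconstant component $C_0$ passes through $p_0$. It defines a punctured curve. For each of its punctures $y$, let $\Sigma_y$ be a small disc around $y$ in $C_0$, together with the tree of components attached at $y$ if $y$ is a node. The $\Sigma_y$ are disjoint.

We have $e(\Sigma_y)>0$, because $C_0$ meets $H$ at $y$ and every component has nonnegative degree. For the same reason $\sum_ye(\Sigma_y)\le d<r$. By Lemma \ref{l-frac}, each $\Sigma_y$ contains one of $x_1,\dots,x_k$. Thus $C_0$ has at most $k$ punctures.

By the choice of $k$ it has exactly $k$, and each $\Sigma_y$ contains exactly one orbifold marked point. By the choice of $d$, the component $C_0$ has degree $d$. So all other components are constant.

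A tree attached at a puncture is mapped to a point of $D$. It does not contain $x_0$, so it carries exactly one marked point. A tree attached elsewhere can carry only $x_0$. But a constant tree with one attaching node and at most one marked point is unstable. Hence $\mathsf C=C_0$, and the punctures are $x_1,\dots,x_k$.

Finally, the order of $f^*D_i$ at $x_j$ lies in $[0,d]$, and the monodromy forces it to be congruent to $u_{ji}$ modulo $r$. It therefore equals $u_{ji}$. q.e.d.

\subsection{Regularity}\label{s43}

\begin{prop}\label{p-reg}
Every element of $\om(J_0,p_0)$ is regular. The space $\N$ is a smooth projective variety of pure dimension $m=-(K_X+D)\cdot\beta+k-2$, and it is isomorphic to $\om(J_0,p_0)$.
\end{prop}

\pf The linearized operator on variations of the map is the $\bar\partial$-operator of $f^*T\X$. Its kernel and cokernel are the cohomology groups of the sheaf of invariant holomorphic sections, on the underlying $\P^1$. We compute this sheaf near $x_j$.

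Suppose that $u_{ji}>0$. A section $h(\tau)\,\partial/\partial w_i$ is invariant exactly when $h$ is $\tau^{u_{ji}}$ times a holomorphic function of $t$. Here we use $u_{ji}<r$. By \eqref{e-lift}, such sections are the multiples of
$$w_i\,\partial/\partial w_i=r\,z_i\,\partial/\partial z_i .$$
The monodromy acts trivially in the remaining directions. So the sheaf is $f^*T_X(-\log D)$.

Now add the variations of the marked domain and impose $f(x_0)=p_0$. The deformation complex becomes
$$T_{\P^1}(-x_0-\dots-x_k)\longrightarrow f^*T_X(-\log D)(-x_0).$$
The cokernel of the full linearization is therefore $H^1(N_f(-x_0))$, which vanishes by Lemma \ref{l-free}.

The lift \eqref{e-lift} can be made in families. By Proposition \ref{p-all} it gives a holomorphic bijection $\N\to\om(J_0,p_0)$ between complex manifolds of dimension $m$, hence an isomorphism. So $\N$ is compact. It is locally closed in the projective coarse moduli space of stable maps to $X$, and thus it is projective. q.e.d.

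\subsection{A nonzero invariant}\label{s44}

\begin{theorem}\label{t-nonzero}
With the choices of \S\ref{s42}, $I_m>0$. Consequently $\om(J,p)$ is nonempty for every $\omega_\X$-compatible $J$ and every $p\in U$.
\end{theorem}

\pf Since $\N$ is nonempty and $H$ is ample, it suffices by Theorem \ref{t-gw} to show that $ev_1:\N\to X$ is finite. If it is not, there is a nonconstant map $B\to\N$ from a smooth projective curve along which $ev_1$ is constant. We get a $\P^1$-bundle $Y\to B$, disjoint sections $Y_0,\dots,Y_k$, and a map $F:Y\to X$ with
$$F^*H=\sum_{j=1}^k\mu_jY_j,\qquad\mu_j=\sum_ia_iu_{ji}>0 .$$
As $F$ contracts $Y_1$, we have $0=F^*H\cdot Y_1=\mu_1Y_1^2$. Two disjoint sections of a $\P^1$-bundle have opposite self-intersections. So $Y_j^2=0$ for all $j$, and $(F^*H)^2=0$.

It follows that $F(Y)$ is a curve, and every map in the family is its normalization. There are only finitely many ways to mark this normalization at a preimage of $p_0$ and at the punctures. This contradicts the choice of $B$. q.e.d.

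\section{Cutting along a contact hypersurface}\label{s5}

We keep the choices of \S\ref{s42}. Let $M=\{\varphi\le R\}$ be the Liouville domain of \S\ref{s22}, and choose $\omega_\X$ for this $M$ by Lemma \ref{l-form}.

\begin{prop}\label{p-cut}
The domain $M$ is $(k,d)$-uniruled.
\end{prop}

\pf Let $J$ be convex on $M$ and let $p\in M^\circ$. The space of compatible complex structures on a symplectic vector space is contractible. So $J$ extends to an $\omega_\X$-compatible structure on $\X$, equal to $J_0$ near $D$. By Theorem \ref{t-nonzero} there is a map $f\in\om(J,p)$.

Choose a nonconstant component $C_0$ and a point $y_0\in C_0$ with $f(y_0)=p$. Let $S$ be the component of $C_0\cap f^{-1}(M^\circ)$ containing $y_0$. Then $f:S\to M^\circ$ is proper and nonconstant, $S$ has genus zero, and the area is at most $H\cdot\beta=d$. It remains to bound $H_1(S;\Q)$.

\medskip\noindent{\bf Step 1. The outer pieces.}
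Normalize $\rho$ so that $\rho=0$ on $\partial M$. Let $M_\epsilon$ be $M$ with the collar $\{-\epsilon<\rho\le0\}$ removed. Take $\epsilon>0$ small and generic. Then $p$ lies in the interior of $M_\epsilon$, the map $f|_{C_0}$ is transverse to $\partial M_\epsilon$, and no node is mapped to $\partial M_\epsilon$.

Let $S_\epsilon$ be the component of $C_0\cap f^{-1}(M_\epsilon)$ containing $y_0$. It is a compact planar surface. Its boundary is nonempty because $M$ is exact. Let $\gamma_1,\dots,\gamma_b$ be the boundary circles, oriented as the boundary of $S_\epsilon$. They bound disjoint discs in $C_0$, outside $S_\epsilon$. Let $\Sigma_a$ be the disc bounded by $\gamma_a$, together with all trees attached to it.

\medskip\noindent{\bf Step 2. Positivity.}
Near $M$, the connection form of $\pi^*\O(H)$ in the frame $s/\|s\|$ is $-2\pi\sqrt{-1}\,\lambda$. Since $\partial\Sigma_a=-\gamma_a$, the Chern--Weil formula gives
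\begin{equation}\label{e-stokes}
e(\Sigma_a)=\int_{\Sigma_a}f^*\omega_\X+\int_{\gamma_a}f^*\lambda .
\end{equation}
The first term is nonnegative. Let $\nu$ be the outward normal of $S_\epsilon$ along $\gamma_a$, and let $j$ be the complex structure of $C_0$. Then $j\nu$ is a positively oriented tangent vector to $\gamma_a$, and
$$\lambda(df(j\nu))=\lambda(J\,df(\nu))=d\rho(df(\nu))>0 .$$
So the second term of \eqref{e-stokes} is positive, and $e(\Sigma_a)>0$.

\medskip\noindent{\bf Step 3. Counting.}
The curve $\mathsf C$ is the union of $S_\epsilon$, the $\Sigma_a$, and the trees attached at nodes in $S_\epsilon$. We have $e(S_\epsilon)=0$. For each of these trees, $e$ is its area and so is nonnegative. The total is $d$. Hence
$$0<e(\Sigma_a)\le d<r .$$
By Lemma \ref{l-frac}, each $\Sigma_a$ contains one of $x_1,\dots,x_k$. The $\Sigma_a$ are disjoint, so $b\le k$ and $\dim H_1(S_\epsilon;\Q)=b-1\le k-1$.

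The surfaces $S_\epsilon$ exhaust $S$ as $\epsilon\to0$. So $H_1(S;\Q)$ is a direct limit of spaces of dimension at most $k-1$, and it satisfies the same bound. q.e.d.

\medskip\noindent{\bf Proof of Theorem \ref{t1}.}
Suppose that $U$ is $k'$-uniruled. The integer $k$ of \S\ref{s42} satisfies $k\le k'$. By Proposition \ref{p-cut}, $M$ is $(k',d)$-uniruled. Theorem \ref{t-mclean}(2) gives the same conclusion, with some other $\Lambda$, for every Liouville domain of $U$. The converse is Theorem \ref{t-mclean}(3). Symplectomorphic varieties have the same Liouville domains, which proves the last assertion. q.e.d.

\section{The logarithmic Kodaira dimension}\label{s6}

We use three results from birational geometry.
\begin{itemize}
\item[(A)] \cite{BDPP} A divisor on a projective manifold which is not pseudoeffective has negative degree on some covering family of irreducible curves.
\item[(B)] \cite{BCHM} Let $(X,\Delta)$ be a projective $\Q$-factorial klt pair with $\Q$-coefficients. If $\Delta$ is big and $K_X+\Delta$ is pseudoeffective, then $K_X+\Delta$ is $\Q$-linearly equivalent to an effective divisor. If $K_X+\Delta$ is not pseudoeffective, then the minimal model program with scaling of an ample divisor ends with a Mori fibre space.
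\item[(C)] \cite[Theorem 1.1]{Xu} A klt Fano variety of positive dimension has a free rational curve in its smooth locus.
\end{itemize}

\begin{prop}\label{p-kod}
Let $U$ be a smooth affine variety of dimension $n$.
\begin{enumerate}
\item $\kb(U)=-\infty$ if and only if $U$ is $1$-uniruled.
\item $\kb(U)<n$ if and only if $U$ is $2$-uniruled.
\end{enumerate}
\end{prop}

\pf Suppose that $U$ is $k$-uniruled. By Lemma \ref{l-free}, every very general point lies on a curve $C$ with $(K_X+D)\cdot C\le k-2$. Such a curve can be chosen outside any given effective divisor. If $k=1$, no positive multiple of $K_X+D$ is effective. If $k=2$, then $K_X+D$ is not the sum of an ample and an effective $\Q$-divisor, so it is not big. This proves both ``if'' parts.

For the converses, fix a small rational $\epsilon>0$ and put $\Delta=D-\epsilon H$. This divisor is effective, and $(X,\Delta)$ is klt.

(1) Let $H_1\in|H|$ be general. Then $(X,\Delta+\epsilon H_1)$ is klt and $\Delta+\epsilon H_1\sim_\Q D$ is big. If $\kb(U)=-\infty$, then $K_X+D$ is not pseudoeffective by (B). By (A) and Proposition \ref{p-a1}, $U$ is $1$-uniruled.

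(2) Suppose that $K_X+D=K_X+\Delta+\epsilon H$ is not big. Then $K_X+\Delta$ is not pseudoeffective. Run its minimal model program with scaling of $H$. By (B) we reach a birational contraction $X\dashrightarrow X'$ and a Mori fibre space $X'\to Z$. Primes will denote strict transforms.

Let $t>0$ be the last scaling number. Then $K_{X'}+\Delta'+tH'$ is nef and trivial on the fibres, and $K_X+\Delta+tH$ is pseudoeffective. Since $K_X+D$ is not big, $t\ge\epsilon$. For a curve $C$ in a fibre we have $H'\cdot C>0$, and so
$$(K_{X'}+D')\cdot C=(\epsilon-t)H'\cdot C\le0 .$$

A general fibre $G$ is a klt Fano variety. By (C) its smooth locus contains a free rational curve. The smooth locus of $G$ lies in that of $X'$ and has trivial normal bundle, so the curve is also free in $X'$.

The inverse map $X'\dashrightarrow X$ is an open embedding away from a closed set of codimension at least two. General deformations of a free curve avoid that set \cite[II.3.7]{K1}, and they sweep out a dense open set. They lift to $X$ with the same degree against $K_X+D$. Thus a very general point of $U$ lies on a punctured curve $f$ with $c(f)\ge0$. By Proposition \ref{p-a2}, $U$ is $2$-uniruled. q.e.d.

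\medskip\noindent{\bf Proof of Theorem \ref{t2}.}
Part (1) follows from Theorem \ref{t1} and Proposition \ref{p-kod}. In the situation of (2), Theorem \ref{t1} and Theorem \ref{t-mclean}(1) show that $V$ is $k$-uniruled whenever $U$ is. Now apply Proposition \ref{p-kod} with $k=1$ and $k=2$. q.e.d.

\medskip\noindent{\bf Proof of Corollary \ref{c3}.}
By Weinstein's theorem, an exact Lagrangian torus has a neighbourhood which is an exactly embedded disc bundle in $T^*T^n$. This disc bundle is a Liouville domain of $V=(\C^*)^n$, and $\kb(V)=0$. Apply Theorem \ref{t2}(2). q.e.d.

\appendix

\section{Bend and break on affine varieties}

We keep the notation of \S\ref{s21}. In both arguments we rescale a degenerating family of maps to obtain a polynomial map. The limit stays in $U$ because $U$ is closed in $\A^N$. Rescalings of this kind appear in the study of non-proper polynomial maps \cite{JL}.

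\subsection{Curves with one puncture}
The reduction to positive characteristic below follows Miyaoka and Mori \cite{MM}.

\begin{prop}\label{p-a1}
Suppose that $X$ is covered by a family of irreducible curves $C$ with $c:=-(K_X+D)\cdot C>0$. Then $U$ is $1$-uniruled.
\end{prop}

\pf Fix an integer $\delta>n(H\cdot C)/c$. Consider the pairs $(x,[\alpha_1:\dots:\alpha_\delta])$, with $x\in U$ and $\alpha_i\in\A^N$ not all zero, such that $x+\sum\alpha_iw^i$ takes values in $U$. They form a closed subscheme of the product of $U$ with a weighted projective space. Its image $W\subset U$ is closed. It consists of the points lying on a nonconstant polynomial curve of degree at most $\delta$. We claim that $W=U$.

Suppose not. Choose a member $C$ of the family which meets $U\setminus W$, and let $g$ be its geometric genus. Spread out all these data and reduce them at a general closed point. We may then work over an algebraically closed field $F$ of characteristic $\ell>0$. The set $W$ has the same description there, and $C$ still meets $U\setminus W$.

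Compose the normalization of $C$ with an iterated Frobenius morphism of degree $q=\ell^e$. This gives a map $f:B\to X$ from a smooth curve of genus $g$. Put
$$A=f^*H,\qquad b=\lceil qc/n\rceil-g .$$
For $e$ large, $b>0$ and $\deg A/b\le\delta$. Choose distinct points $y_1,\dots,y_b\in B$ which are mapped into $U\setminus W$.

The scheme $\operatorname{Hom}(B,X)$ has dimension at least $-q\,K_X\cdot C+n(1-g)$ at $f$ \cite[II.1]{K1}. For a map $h$ near $f$, the conditions $h^*D_i=f^*D_i$ amount to $q\,D\cdot C$ equations. The conditions $h(y_a)=f(y_a)$ amount to $nb$ equations. The solutions therefore form a family of dimension at least
$$qc+n(1-g-b)\ge1 .$$

Let $T\subset H^0(B,\O(A))^N$ be the closed set of tuples $h$ which map $B\setminus A$ into $U$ and satisfy $h(y_a)=f(y_a)$ for all $a$. It is affine, and we have just seen that it has positive dimension. So it has a point $h$ over $F((z))$ with a pole. Write $h=z^{-m}\tilde h$, where $m>0$ and $\tilde h$ is integral with nonzero reduction $\bar h$.

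Since $h(y_a)$ is integral, $\bar h$ vanishes at every $y_a$. A nonzero component of $\bar h$ has at most $\deg A$ zeros. So at some $y_a$ the order of vanishing $\nu$ of $\bar h$ satisfies $1\le\nu\le\delta$. In a local parameter $t$ at this point,
$$h=f(y_a)+\sum_{i\ge1}\alpha_it^i .$$
The $z$-adic valuations satisfy $v(\alpha_i)\ge-m$, with equality for $i=\nu$. Put $\theta=\max_i\big(-v(\alpha_i)/i\big)$. Then $\theta\ge m/\nu$, and the maximum is attained only at indices $i\le\nu$.

Adjoin a root of $z$ and substitute $t=z^\theta w$. The resulting series has integral coefficients. Its reduction is a nonconstant polynomial in $w$ of degree at most $\nu$, with constant term $f(y_a)$. It satisfies the equations of $U$, because $h$ does. Hence $f(y_a)\in W$, a contradiction. q.e.d.

\subsection{Curves with two punctures}
We now work over $\C$ again. The weighted cone of coefficients used below is a space of quasimaps. A similar cone is used for another purpose in \cite{O}.

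\begin{prop}\label{p-a2}
Suppose that a very general point $p\in U$ lies on a punctured curve $f$ with $c(f)\ge0$. Then $p$ lies on a punctured curve with at most two punctures.
\end{prop}

\pf Among the curves $f$ through $p$ with $c(f)\ge0$, take one with the least number $k$ of punctures. We may assume that $k\ge3$. Choose coordinates with $p=0\in\A^N$ and $f(\infty)=p$. Let $t_1,\dots,t_k\in\C$ be the punctures, and write $f^*H=\sum\mu_jt_j$. Then
\begin{equation}\label{e-rat}
f(t)=\frac{P(t)}{\prod_j(t-t_j)^{\mu_j}},\qquad P\in\C[t]^N,\quad\deg P<\sum_j\mu_j .
\end{equation}

Keep the $\mu_j$ fixed. Let $Z$ be the set of all $(t_1,\dots,t_k,P)$ for which \eqref{e-rat} takes values in $U$. Here the $t_j$ may coincide and $P$ may vanish. Clearing denominators shows that $Z$ is closed in an affine space. Rescaling $t$ gives a $\C^*$-action on $Z$ with positive weights.

By Lemma \ref{l-free}, the deformations of $f$ through $p$ have dimension $c(f)+k-2$. The affine changes of the coordinate $t$ add two more. So the point given by $f$ lies on an irreducible component $Z_0$ of $Z$ with $\dim Z_0\ge c(f)+k$. Since $Z_0$ is a cone, it contains the origin. Hence $Z_0\cap\{t_1=t_2\}$ has an irreducible component $Z_1$ with
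$$\dim Z_1\ge c(f)+k-1\ge k-1 .$$

\medskip\noindent{\bf Case 1. $P$ is not identically zero on $Z_1$.}
On a dense open subset of $Z_1$, formula \eqref{e-rat} defines punctured curves $f'$ through $p$ with constant class and contact data. Their punctures lie among $t_2,\dots,t_k$. So they have $k'\le k-1$ punctures.

A point of this open subset is determined, up to finitely many choices, by the parametrized curve $f'$ and by $k-1-k'$ of the $t_j$. By Lemma \ref{l-free},
$$\dim Z_1\le\big(c(f')+k'\big)+(k-1-k')=c(f')+k-1 .$$
Thus $c(f')\ge c(f)\ge0$. This contradicts the minimality of $k$.

\medskip\noindent{\bf Case 2. $P=0$ on $Z_1$.}
By dimension, $Z_1$ is the whole linear space $\{P=0,\ t_1=t_2\}$. So $Z_0$ contains a point at which $P=0$ and $t_3$ differs from all the other $t_j$. The points of $Z_0$ for which \eqref{e-rat} has a pole at $t_3$ and the $t_j$ are distinct form a dense open set. Approach the chosen point by a sequence in this set, and let $f_\nu$ be the corresponding maps.

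Then $f_\nu\to0$ uniformly on a small circle around $t_3$. Inside that circle, write
$$f_\nu(t)=\sum_{i=1}^{\mu_3}\frac{\alpha_{i,\nu}}{(t-t_{3,\nu})^i}+R_\nu(t)$$
with $R_\nu$ holomorphic. By Cauchy's formula, $\alpha_{i,\nu}\to0$, and $R_\nu\to0$ uniformly near $t_3$. Put $\epsilon_\nu=\max_i|\alpha_{i,\nu}|^{1/i}$. These numbers are positive and tend to zero.

After passing to a subsequence, $f_\nu(t_{3,\nu}+\epsilon_\nu/w)$ converges for $w\ne0$ to a nonconstant polynomial $\sum_{i\ge1}\alpha_iw^i$. This polynomial takes values in the closed set $U$, and it sends $0$ to $p$. So $p$ lies on a curve with one puncture. q.e.d.

\end{document}
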